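\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Two-rich points of curves in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $n$ algebraic curves of degree at most $D$ in $d$-dimensional space determine $O(n^{d/(d-1)})$ two-rich points unless, for some $2\le j\le d-1$, more than $n^{(j-1)/(d-1)}$ of them lie in a doubly ruled $j$-dimensional variety of degree at most $j!D^j$. The field is arbitrary, provided $n\le p^{d-1}$ in characteristic $p$. This settles conjectures of Guth and of Guth and Zahl. We deduce the bound from a structure theorem in which the degree $j!D^j$ is best possible.
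\end{abstract}

\section{Introduction}
This paper extends the Guth--Katz bound on intersection points of lines in $\RR^3$ to curves in all dimensions. Throughout, $K$ is an algebraically closed field of characteristic $p$, and we put $p=\infty$ in characteristic zero. We fix integers $d\ge2$ and $D\ge1$. A \emph{curve} always means an irreducible algebraic curve of degree at most $D$.

\begin{defn}[Rich points and doubly ruled varieties]
For a set $\cL$ of curves, $\cP_r(\cL)$ is the set of points lying on at least $r$ of them. An irreducible variety $W$ is \emph{doubly ruled} if each point of some dense open subset of $W$ lies on two distinct curves contained in $W$.
\end{defn}

Guth and Zahl obtained the following bound in four real dimensions.

\begin{thm}[\cite{GZ2}]\label{GZthm}
Given $\epsilon>0$, there is an $E$ with the following property. If a set $\cL$ of $n$ curves in $\RR^4$ has at most $n^{2/3+\epsilon}$ members in each hypersurface of degree at most $E$, and at most $n^{1/3+2\epsilon}$ in each surface of degree at most $100D^2$, then $|\cP_2(\cL)|=O_{D,\epsilon}(n^{4/3+3\epsilon})$.
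\end{thm}

Our main theorem removes the $\epsilon$, gives explicit degrees, and lifts the restrictions on the dimension and the field.

\begin{thm}\label{main}
Let $\cL$ be a set of $n\le p^{d-1}$ curves in $K^d$. Suppose that for $2\le j\le d-1$, each doubly ruled variety of dimension $j$ and degree at most $j!D^j$ contains at most $n^{\frac{j-1}{d-1}}$ curves of $\cL$. Then
\[ |\cP_2(\cL)|=O_{d,D}\big(n^{\frac d{d-1}}\big). \]
\end{thm}

This proves Guth's conjecture \cite[Conjecture 2.5]{G2}, and the bound is sharp. When $d=4$ it reads $O(n^{4/3})$, and one only has to examine surfaces of degree at most $2D^2$ and hypersurfaces of degree at most $6D^3$. Other fields, such as $\RR$, are handled by passing to the algebraic closure. If the curves are defined over a subfield, then only varieties defined over that subfield are needed (see Section \ref{proofSec}).

\subsection{Previous work}
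The case $d=3$ is due to Guth and Katz \cite{GK} for real lines and to Koll\'ar \cite{K} for lines over other fields. Guth and Zahl \cite{GZ1} proved it for curves, with $100D^2$ in place of $2D^2$ and with $n\le c_Dp^2$.

The closest result in higher dimensions is due to Walsh \cite[Theorem 1.3]{W}. For curves of bounded degree it gives
\[ |\cP_2(\cL)|=O\Big(n\sum_{j=2}^d \cD_j^{1/(j-1)}\Big),\qquad \cD_j=\max_{\dim W=j}\frac{|\{\gamma\in\cL:\gamma\subset W\}|}{\deg W}. \]
Walsh's theorem needs no hypothesis on $p$, and it also treats curves of large degree. To apply it, however, one must control varieties $W$ of \emph{every} degree. Tidor, Yu and Zakharov \cite{TYZ} extended his method to higher-dimensional flats, again in terms of varieties of every degree. They also developed the theory of approximate complete intersections and a Cayley--Monge--Salmon theorem for flats. The point of Theorem \ref{main} is that all varieties of degree above $j!D^j$ may be ignored. To our knowledge, the sharp bound was not previously known for any $d\ge4$ under a hypothesis on varieties of bounded degree, even for real lines.

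Bounds on $r$-rich points for large $r$ were proved by Sharir and Solomon \cite{SS} for lines in $\RR^4$, and by Sharir, Sheffer and Solomon \cite{SSS}, with an $\epsilon$ loss, for curves in $\RR^d$. Section \ref{rSec} gives $r$-rich bounds in all dimensions with no such loss.

\subsection{Outline of the proof}
We will break an arbitrary set of curves into pieces that barely interact.

\begin{defn}[Splitting]
A partition of a finite set of curves into classes is a \emph{$T$-splitting} if one can mark at most $T$ points on each curve so that, whenever two curves from different classes meet at a point, that point is marked on at least one of them.
\end{defn}

\begin{thm}[Structure theorem]\label{structure}
There is a constant $C=C(d,D)$ with the following property. For each real number $1\le A\le p$, every finite set of curves in $K^d$ has a $CA$-splitting in which each class is either
\begin{itemize}
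\item a single curve, or
\item a set of more than $A^{j-1}$ curves in a doubly ruled variety of dimension $j$ and degree at most $j!D^j$, for some $2\le j\le d$.
\end{itemize}
\end{thm}

If $\cL$ has $n$ curves and the classes are $\cL_i$, then counting marked points gives
\[ \Big|\cP_2(\cL)\setminus\bigcup_i\cP_2(\cL_i)\Big|\le CAn. \]
Take $A=n^{1/(d-1)}$. Under the hypothesis of Theorem \ref{main} every class is a single curve, so that theorem follows. For $d\ge3$, taking $A=n^{1/(d-1)+(d-2)\epsilon}$ proves \cite[Conjecture 6.2]{GZ2} for large $n$, since at most $n/A^{j-1}$ classes have dimension $j$.

The proof of Theorem \ref{structure} descends through the dimensions. At most $A^{j-1}$ curves in a $j$-dimensional variety can be trapped in a hypersurface section of degree $O(A)$. The difficulty is to get from this section back to varieties of bounded degree, while marking only $O(A)$ points on each curve.

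Section \ref{chartSec} finds a smooth variety $W$, defined by equations of degree $O(A)$, in which some of the curves are well spread out. The main step is Proposition \ref{pencil}. If $\deg W$ is too large, it produces a nonconstant rational function of degree $O(A)$ that is constant on almost every curve in $W$. The level sets of this function then split the curves into families of lower dimension.

To find the function, we view families of curves as derivations. If there is no such function, then composing the flows of these derivations sweeps out all of $W$, and this bounds the Hilbert function of $W$. Section \ref{derSec} proves such a bound, and then sharpens it by reducing modulo an auxiliary prime. We obtain uniformity in $W$ from an ultraproduct, so the proof gives no explicit value for $C$.

\section{Notation and background}
\subsection{Notation}
Implicit constants may depend on $d$ and $D$. A variety is a Zariski closed subset of $K^d$. It has \emph{complexity} at most $T$ if it is the common zero set of some polynomials of degree at most $T$. We write $Z(\cdot)$ for zero sets and $I(X)$ for the ideal of $X$. The Hilbert function $h_X(t)$ is the dimension of the space of restrictions to $X$ of polynomials of degree at most $t$.

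\subsection{Algebraic geometry}
By B\'ezout's theorem, a curve $\gamma\not\subset Z(f)$ meets $Z(f)$ in at most $D\deg f$ points. Hence $h_\gamma(t)\le Dt+1$. An irreducible variety $W$ has complexity at most $\deg W$ \cite{He}. If $V$ has pure dimension $j$, then by \cite{Ch}, for integers $t\ge1$,
\begin{equation}\label{upper}
h_V(t)\le \deg V\binom{t+j}{j}.
\end{equation}

Let $W$ be irreducible of dimension $j$, and let $(u,y)\in K^j\times K^{d-j}$ be generic linear coordinates. By Noether normalization, the homogeneous coordinate ring of the projective closure of $W$ is finite over $K[x_0,u]$. Moreover, $K(W)/K(u)$ is separable of degree $\deg W$ and is generated by a linear form $\lambda$. It follows that the trace of a polynomial of degree at most $t$ is a polynomial in $u$ of degree at most $t$. Considering the functions $u^\alpha\lambda^i$ with $i<E$, we also get
\begin{equation}\label{lower}
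h_W(t)\ge E\binom{t-E+1+j}{j}\qquad\text{for integers } 1\le E\le\deg W,\quad t\ge E.
\end{equation}
In particular, $h_W(t)\ge t^j/j!$ for all real $t\ge1$.

\begin{lemma}\label{ruled}
There is a constant $T_0\ge 4\,d!D^d$ with the following property. If an irreducible variety $W$ of degree at most $d!D^d$ is not doubly ruled, then some $f\notin I(W)$ of degree at most $T_0$ vanishes at each point that lies on two distinct curves contained in $W$.
\end{lemma}
\begin{proof}
Irreducibility, dimension and degree are constructible conditions on varieties of bounded complexity. By quantifier elimination, the set $Y$ of points in question is therefore a Boolean combination of $O(1)$ sets $Z(f_i)$ with $\deg f_i=O(1)$. Let $f$ be the product of the $f_i\notin I(W)$. Then $W\setminus Z(f)$ is either contained in $Y$ or disjoint from it. The first case would make $W$ doubly ruled.
\end{proof}

\section{Finding a smooth piece of a set}\label{chartSec}
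Let $W$ be irreducible of dimension $j$. We call $g_1,\dots,g_{d-j}\in I(W)$ \emph{local equations} for $W$ if their gradients are linearly independent at some point of $W$. We write $Z(g)=Z(g_1,\dots,g_{d-j})$.

\begin{prop}\label{chart}
Let $M,T\ge1$ and $X\subset K^d$. Suppose that $\emptyset\ne X\setminus Z(P_0)\subset Z_0$, where $\deg P_0\le T$, the variety $Z_0$ has complexity at most $T$, and $\dim(Z_0\setminus Z(P_0))\le j$. Then there are a number $1\le\delta=O_M(T)$, an irreducible variety $W$ of dimension at most $j$ with local equations $g$ of degree at most $\delta$, and a polynomial $Q$ of degree at most $\delta$, such that
\begin{itemize}
\item[(a)] $X\setminus Z(Q)\subset Z(g)\setminus Z(Q)\subset W$;
\item[(b)] each polynomial of degree at most $M\delta$ that vanishes on $X\setminus Z(Q)$ vanishes on $W$.
\end{itemize}
\end{prop}

We deduce this from the next lemma. It belongs to the circle of ideas in \cite{CP,W,TYZ}, and we prove the form that we need.

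\begin{lemma}\label{equations}
There is a constant $C_1=C_1(d)$ with the following property. Let $Z$ have complexity at most $S$, where $S\ge1$, and let $V$ be a nonempty union of $j$-dimensional components of $Z$. Then some component $W$ of $V$ has local equations $g_1,\dots,g_{d-j}\in I(V)$ and a polynomial $R\notin I(W)$, all of degree at most $C_1S$, with $Z(g)\setminus Z(R)\subset W$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{chart} using Lemma \ref{equations}]
For $S\ge T$, let $i(S)$ be the least value of $\dim(Z\setminus Z(P))$ over pairs $(Z,P)$ such that $Z$ has complexity at most $S$, $\deg P\le S$, and $\emptyset\ne X\setminus Z(P)\subset Z$. This function is nonincreasing, with values in $\{0,\dots,j\}$. Put $B=(M+1)(C_1+1)$. For some $S\in\{T,BT,\dots,B^jT\}$ we have $i(S)=i(BS)$. Call this value $i$, and let $(Z,P)$ attain $i(S)$.

Let $X'=X\setminus Z(P)$. Let $Z'\subset Z$ be the common zero set of the elements of $I(X')$ of degree at most $BS$. Then $\dim(Z'\setminus Z(P))=i$. Let $V$ be the union of the $i$-dimensional components of $Z'$ not contained in $Z(P)$. These are also components of $Z$.

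A polynomial $F$ of degree at most $(B-1)S$ vanishes on $X'$ if and only if it vanishes on $V$. One direction holds because $V\subset Z'$. For the other, if $F$ vanished on $V$ but not on $X'$, then the pair $(Z',PF)$ would give $i(BS)<i$.

Apply Lemma \ref{equations} to $Z$ and $V$, and put $Q=PR$ and $\delta=(C_1+1)S$. The local equations vanish on $V$ and hence on $X'$, which gives (a). If $F$ is as in (b), then $FR$ has degree at most $(B-1)S$ and vanishes on $X'$. It therefore vanishes on $W$, and so does $F$.
\end{proof}

For polynomials $f_1,\dots,f_c$ in $y=(y_1,\dots,y_c)$, possibly involving other variables as well, write
\[ f_l(y)-f_l(y')=\sum_m b_{lm}(y,y')(y_m-y_m'),\qquad \deg b_{lm}\le\deg f_l. \]
The \emph{Bezoutian} is $B_f(y,y')=\det(b_{lm})$. Its value $B_f(y,y)$ is the Jacobian determinant. By Cramer's rule,
\begin{equation}\label{cramer}
(y_m-y'_m)B_f(y,y')\in\big(f_1(y)-f_1(y'),\dots,f_c(y)-f_c(y')\big).
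\end{equation}
The following interpolation lemma is known (compare \cite{CP}). We prove it by the duality argument of Scheja and Storch \cite{ScSt}.

\begin{lemma}\label{interp}
Let $\mathbf k$ be algebraically closed, and let $\Sigma$ be a set of isolated points of a variety in $\mathbf k^c$ of complexity at most $S$. Then every function $\Sigma\to\mathbf k$ is the restriction of a polynomial of degree at most $cS$.
\end{lemma}
\begin{proof}
The points of $\Sigma$ remain isolated zeros of $c$ generic linear combinations $f_1,\dots,f_c$ of the defining equations. Let $\cA$ be the product of the local rings of $\mathbf k[y]/(f)$ at these points. Define $\Phi\colon\cA^*\to\cA$ by $\Phi(\lambda)=(1\otimes\lambda)B_f$. By \eqref{cramer}, $\Phi$ is $\cA$-linear.

If $\ker\Phi\ne0$, then it contains a simple submodule, and hence the evaluation at some $z\in\Sigma$. The image of this evaluation is $B_f(y,z)$. Wiebe's lemma \cite[\S2.3]{BH} says that if $f_l=\sum_m b_{lm}(y_m-z_m)$ is a system of parameters at $z$, then $\det(b_{lm})$ generates the socle of the local ring of $\mathbf k[y]/(f)$ at $z$. So $B_f(y,z)\ne0$ in $\cA$. Thus $\Phi$ is injective, and hence onto. Its values are represented by polynomials of degree at most $cS$.
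\end{proof}

\begin{proof}[Proof of Lemma \ref{equations}]
We may assume that $S$ is an integer and that $c=d-j\ge1$. Put $\rho=2cS+1$ and $t=(2j+1)\rho$. Suppose that no component of $V$ has local equations in $I(V)$ of degree at most $t$.

Take generic coordinates $(u,y)$, let $\mathbf k$ be the algebraic closure of $K(u)$, and write $Y_u\subset\mathbf k^c$ for the geometric generic fiber of a variety $Y$. The set $V_u$ consists of $N=\deg V$ isolated points of $Z_u$. By our supposition, each $z\in V_u$ has a nonzero vector $\tau_z\in\mathbf k^c$ such that $\tau_z\cdot\nabla_yF(z)=0$ for all $F\in I(V)$ of degree at most $t$. These $F$ are therefore killed by the $K[u]$-linear map
\[ K[u,y]\to\mathbf k^{2N},\qquad F\mapsto\big(F(z),\ \tau_z\cdot\nabla_yF(z)\big)_{z\in V_u}. \]

Lemma \ref{interp} gives $e_z\in\mathbf k[y]$ of degree at most $cS$ that equals $1$ at $z$ and $0$ on the rest of $V_u$. Multiplying $e_z^2$ by affine functions, we see that the images of the monomials in $y$ of degree at most $\rho$ span $\mathbf k^{2N}$ over $\mathbf k$. Choose $2N$ of these monomials whose images form a basis. Their products with the monomials in $u$ of degree at most $t-\rho$ have $K$-independent images. Hence
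\[ h_V(t)\ge2N\binom{t-\rho+j}{j}\ge 2N\Big(1-\frac{j\rho}t\Big)\binom{t+j}j>N\binom{t+j}j, \]
contrary to \eqref{upper}. So some component $W$ has local equations $g$ in $I(V)$ of degree at most $t$.

Now choose new generic coordinates $(u,y)$. Then $J=\det(\partial g/\partial y)\notin I(W)$. Every component of $Z(g)$ has dimension at least $j$, so it dominates $K^j$. The trace
\[ R(u,y)=\sum_{z\in W_u}B_g(u,y,z) \]
is a polynomial of degree at most $ct$. By \eqref{cramer}, $B_g(u,y,z)=0$ for distinct $y,z\in Z(g)_u$. Thus $R=J$ on $W$, and $R=0$ on every other component of $Z(g)$.
\end{proof}

\section{Derivations whose trajectories have low degree}\label{derSec}
In this section $\Omega$ is a field of characteristic zero with commuting derivations $\partial_1,\dots,\partial_j$. A \emph{constant} is an element killed by all of them. We are given $x=(x_1,\dots,x_d)\in\Omega^d$ such that $(\partial_ix_l)_{i,l\le j}$ is the identity matrix. Let $\Delta=\sum_i\Omega\partial_i$. For $k\ge1$, let $v_k\in\Omega^N$, $N=\binom{k+d}d$, be the vector of monomials in $x$ of degree at most $k$. Operators act on vectors coordinatewise.

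\begin{defn}[Short derivation]
A derivation $\xi\in\Delta$ is \emph{short} if for every $k\ge1$, the vectors $\xi^mv_k$, $m\ge0$, span a space of dimension at most $Dk+1$.
\end{defn}

This span is the smallest $\xi$-stable subspace containing $v_k$, so $\Omega$-multiples of short derivations are short. Let $\fg\subset\Delta$ be the smallest $\Omega$-subspace that contains the short derivations and is closed under brackets. Put $e=\dim\fg$. Let $H(k)$ be the dimension of the smallest $\fg$-stable subspace of $\Omega^N$ containing $v_k$.

\begin{prop}\label{growth}
\begin{itemize}
\item[(a)] $H(k)\le\binom{eDk+e}{e}$ for all $k$.
\item[(b)] Suppose that $e=j$, and that $\Omega$ is algebraic over the field generated by $x_1,\dots,x_j$ and the constants. Then for every sufficiently large prime $\ell$, we have $H(k)\le\ell^j$ whenever $Dk<\ell$.
\end{itemize}
\end{prop}

Part (a) is a formal version of the method of Nadel \cite{N} and Campana \cite{Ca} for bounding the degree of a variety connected by chains of curves; see also Hwang \cite{Hw}. Part (b) was suggested by the vanishing of $p$-curvature for algebraic flows and by the Frobenius--Seshadri constants of \cite{MS}.

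\subsection{Composing flows}
Let $\FF$ be the fraction field of $\Omega[[t_1,\dots,t_j]]$, with $\partial_it_l=0$. For short derivations $\xi_1,\dots,\xi_m$, where $m\le e$, define
\[ \sigma_i=\exp(t_{i+1}\xi_{i+1})\cdots\exp(t_m\xi_m),\qquad \sigma=\sigma_0,\qquad \eta_i=\sigma_i^{-1}\xi_i\sigma_i. \]
The $\sigma_i$ are automorphisms of $\FF$. Each $\eta_i$ is a power series with coefficients in $\fg$, because $\exp(-t\xi)\,\zeta\exp(t\xi)=\exp(-t\ad_\xi)\zeta$. Differentiating $\sigma$ gives
\begin{equation}\label{theta}
\theta_i:=\sigma^{-1}\circ\frac{\partial}{\partial t_i}\circ\sigma=\frac{\partial}{\partial t_i}+\eta_i\qquad(1\le i\le m).
\end{equation}
In particular, the $\theta_i$ commute. Call $\xi$ \emph{normalized} if $\xi x_l=1$ for some $l\le j$. The next lemma is an algebraic form of the orbit theorem \cite{Su}.

\begin{lemma}\label{orbit}
There are normalized short derivations $\xi_1,\dots,\xi_e$ for which $\eta_1,\dots,\eta_e$ is a basis of $\FF\fg$.
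\end{lemma}
\begin{proof}
Take a longest sequence of normalized short derivations for which $\eta_1,\dots,\eta_m$ are independent over $\FF$. Let $S$ be their span, and suppose that $m<e$. Appending $\xi$ to the sequence replaces the $\eta_i$ by the conjugates of $\eta_1,\dots,\eta_m,\xi$ under $\exp(t_{m+1}\xi)$. Conjugation preserves independence, so by maximality $S$ contains every short derivation.

Let $\zeta,\zeta'\in S\cap\Delta$, and put $\mathcal T=\sum_i\FF\,\partial/\partial t_i$. By \eqref{theta} there are $\tau,\tau'\in\mathcal T$ with $\zeta+\tau,\zeta'+\tau'\in\sum_i\FF\theta_i$. The bracket of these two derivations lies in $\sum_i\FF\theta_i$. It equals $[\zeta,\zeta']$ modulo $\mathcal T$, since $\zeta$ and $\zeta'$ commute with each $\partial/\partial t_i$. As $\FF\Delta\cap\mathcal T=0$, we get $[\zeta,\zeta']\in S$. Hence $\fg\subset S$, which contradicts $m<e$.
\end{proof}

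Fix such a sequence. We will use the identity
\begin{equation}\label{leibniz}
\frac{\xi^m}{m!}(\zeta w)=\sum_{a+b=m}\frac{\ad_\xi^a\zeta}{a!}\Big(\frac{\xi^b}{b!}w\Big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{growth}(a)]
Let $O_s$ be the $\Omega$-span of the vectors $\zeta_1\cdots\zeta_iv_k$ with $0\le i\le s$ and $\zeta_1,\dots,\zeta_i\in\fg$. Ordered monomials in a basis of $\fg$ suffice to span it, so $\dim O_s\le\binom{s+e}e$.

If $\xi$ is short, then $\xi^mO_s\subset O_{s+Dk}$ for every $m$. For $s=0$ this holds because $v_k,\xi v_k,\dots,\xi^{Dk}v_k$ span a $\xi$-stable space. The general case follows from \eqref{leibniz} by induction on $s$. Thus every coefficient of the power series $\sigma v_k$ lies in $O=O_{eDk}$.

Let $U=\{w\in\Omega^N:\sigma w\in\FF O\}$. This is an $\Omega$-subspace containing $v_k$. Since $\sigma$ preserves linear independence, $\dim U\le\dim O$. For $w\in U$, \eqref{theta} gives
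\[ \sigma\eta_iw=\sigma\theta_iw=\frac{\partial}{\partial t_i}\sigma w\in\FF O. \]
Each $\zeta\in\fg$ is an $\FF$-combination of the $\eta_i$, so $\sigma\zeta w\in\FF O$. Therefore $U$ is $\fg$-stable, and $H(k)\le\dim O$.
\end{proof}

\subsection{Reduction modulo a prime}
\begin{proof}[Proof of Proposition \ref{growth}(b)]
Here $\fg=\Delta$, so $H(k)$ is the rank of the family of all vectors $\partial^\alpha v_k$. Replace $\Omega$ by the subfield generated by $x$, the coefficients of $\xi_1,\dots,\xi_j$, and the finitely many constants in algebraic equations that relate these elements to $x_1,\dots,x_j$. This subfield is stable under the $\partial_i$, and the rank is unchanged. So we may assume that $\Omega$ is finitely generated over $\mathbb Q$. Below, $\xi$ is any one of $\xi_1,\dots,\xi_j$.

\emph{Step 1: the flows are algebraic.} Let $F$ be a polynomial over $\Omega$ of degree at most $k$, and let $w=F(\exp(t\xi)x)\in\Omega[[t]]$. We claim that
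\begin{equation}\label{algebraic}
P(t,w)=0\quad\text{for some nonzero polynomial $P$ over $\Omega$ with }\deg_tP\le Dk.
\end{equation}
The series of this form are the linear combinations of the coordinates of $\exp(t\xi)v_k$. Since $\xi$ is short, they form a space of dimension at most $Dk+1$. Since $\xi$ is normalized, $t$ itself has this form with $F$ of degree one. Hence the $(Dk+1)(L+1)$ products $t^aw^b$ with $a\le Dk$ and $b\le L$ lie in a space of dimension at most $D(Dk+kL)+1$. For large $L$ they are dependent, which proves \eqref{algebraic}.

The map $\exp(t\xi)\colon\Omega\to\Omega[[t]]$ is a ring embedding that fixes the constants. By \eqref{algebraic} and our hypothesis on $\Omega$, all its values are algebraic over $\Omega(t)$.

\emph{Step 2: choosing a valuation.} Let $s$ be a transcendence basis of $\Omega$ over $\mathbb Q$, and let $\mathcal R$ be the integral closure of $\mathbb Z[s]$ in $\Omega$. This is a finitely generated normal domain. For each prime $\ell$, let $\cO$ be its localization at a minimal prime over $\ell$. Then $\cO$ is a discrete valuation ring; let $\pi$ be a uniformizer. Any fixed nonzero element of $\Omega$ is a unit of $\cO$ for all large $\ell$.

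Eisenstein's theorem states that in characteristic zero, the coefficients of an algebraic power series lie in a finitely generated ring. Apply it to the images under $\exp(t\xi)$ of a finite set of generators of $\mathcal R$. For large $\ell$ we get $\exp(t\xi)\mathcal R\subset\cO[[t]]$. Then $\exp(t\xi)\cO\subset\cO[[t]]$, since a series with unit constant term is invertible. Thus for all large $\ell$:
\begin{itemize}
\item $\cO$ contains $x_1,\dots,x_d$ and is preserved by all $\partial_i$ and all $\xi_i^m/m!$;
\item some coefficient of the nonzero series $\det(\eta_ix_l)_{i,l\le j}$ is a unit of $\cO$.
\end{itemize}
Fix such an $\ell$, and let $Dk<\ell$. The module $\Lambda=\sum_\alpha\cO\,\partial^\alpha v_k\subset\cO^N$ is free of rank $H(k)$, and it is stable under $\sum_i\cO\partial_i$.

\emph{Step 3: the flows preserve $\Lambda$.} Put $w_m=\xi^mv_k/m!\in\cO^N$. For $m\le Dk$ we have $w_m\in\Lambda$, because $m!$ is a unit. Suppose that some $w_m\notin\Lambda$. Then there is a linear functional $\lambda$ on $\Omega^N$ with $\lambda(\Lambda)\subset\cO$ and $\lambda(w_m)\notin\cO$. After multiplying $\lambda$ by a suitable positive power of $\pi$, the series $w=\sum_m\lambda(w_m)t^m$ lies in $\cO[[t]]$, and its reduction $\bar w$ modulo $\pi$ is nonzero and divisible by $t^{Dk+1}$.

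Scale the polynomial in \eqref{algebraic} so that it has coefficients in $\cO$ and a nonzero reduction $\bar P$. Cancel powers of $\bar w$ in the equation $\bar P(t,\bar w)=0$. This shows that $\bar w$ divides a nonzero polynomial in $t$ of degree at most $Dk$, which is impossible. So all $w_m$ lie in $\Lambda$.

If $\zeta\in\sum_i\cO\partial_i$, then $\ad_\xi^a\zeta/a!$ is a coefficient of $\exp(t\xi)\,\zeta\exp(-t\xi)$. It is thus an element of $\Delta$ that preserves $\cO$, so it also lies in $\sum_i\cO\partial_i$. By \eqref{leibniz}, the Leibniz rule, and induction on $|\alpha|$, every $\xi^m/m!$ maps $\cO\,\partial^\alpha v_k$ into $\Lambda$. Hence these operators preserve $\Lambda$.

\emph{Step 4: counting generators.} Write $\mathbf t=(t_1,\dots,t_j)$. By Steps 2 and 3, the operators $\sigma_i^{\pm1}$ and $\eta_i^m/m!$ preserve $\cO[[\mathbf t]]$ and $\Lambda[[\mathbf t]]$. In particular,
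\begin{equation}\label{pcurv}
\eta_i^\ell\Lambda[[\mathbf t]]\subset\pi\Lambda[[\mathbf t]].
\end{equation}
Let $\cO'$ be the localization of $\cO[[\mathbf t]]$ at the prime ideal $(\pi)$. By Step 2, the $\eta_i$ form a basis of $\sum_i\cO'\partial_i$. By induction on the order, each $\partial^\alpha$ is an $\cO'$-combination of ordered monomials $\eta_1^{\beta_1}\cdots\eta_j^{\beta_j}$. So the vectors $\eta_1^{\beta_1}\cdots\eta_j^{\beta_j}v_k$ generate $\cO'\Lambda$, which is free of rank $H(k)$. By \eqref{pcurv}, those with some $\beta_i\ge\ell$ lie in $\pi\cO'\Lambda$. The remaining $\ell^j$ vectors span $\cO'\Lambda/\pi\cO'\Lambda$, so $H(k)\le\ell^j$.
\end{proof}

\section{Curves on varieties of high degree}
The following result takes the place of ruled surface theory.

\begin{prop}\label{pencil}
There is a constant $M=M(d,D)\ge1$ with the following property. Let $W\subset K^d$ be irreducible of dimension $j\ge1$ and degree greater than $j!D^j$. Suppose that $W$ has local equations of degree at most $\delta$, where $\delta\ge1$ and $M\delta<p$. Then there are polynomials $F$ and $G\notin I(W)$ of degree at most $M\delta$ such that $F/G$ is nonconstant on $W$, but is constant on each curve $\gamma\subset W$ with $\gamma\not\subset Z(G)$.
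\end{prop}

\begin{proof}
Suppose not. For each positive integer $\nu$, take a counterexample $(K_\nu,W_\nu,\delta_\nu)$ for $M=\nu$, of characteristic $p_\nu>\nu\delta_\nu$. We may take $\delta_\nu$ to be the least possible degree bound for local equations of $W_\nu$, since lowering it keeps the counterexample. Fix a nonprincipal ultrafilter; ``almost all $\nu$'' refers to it. We may assume that $j$ does not depend on $\nu$. After permuting coordinates, the Jacobian determinant $J_\nu$ of the local equations with respect to $x_{j+1},\dots,x_d$ is not in $I(W_\nu)$.

\emph{Step 1: a differential field.} Implicit differentiation gives commuting derivations $\partial_1,\dots,\partial_j$ of $K_\nu[W_\nu][1/J_\nu]$ with $d\phi=\sum_{i\le j}(\partial_i\phi)\,dx_i$. Each $J_\nu\partial_ix_l$ is given by a polynomial of degree at most $d\delta_\nu$.

Let $\LL$ be the subfield of the ultraproduct of the fields $K_\nu(W_\nu)$ consisting of the elements represented by quotients of polynomials of degree $O(\delta_\nu)$. In this proof, the constant in $O(\delta_\nu)$ may depend on anything except $\nu$. The field $\LL$ has characteristic zero and is stable under the $\partial_i$. It contains $x_1,\dots,x_d$ and the ultraproduct $\KK$ of the $K_\nu$.

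\emph{Step 2: an ideal that records the curves.} Say that a statement holds for \emph{typical} curves if there are polynomials $G_\nu\notin I(W_\nu)$ of degree $O(\delta_\nu)$ such that, for almost all $\nu$, it holds for every curve $\gamma\subset W_\nu$ not contained in $Z(G_\nu)$. This notion is preserved under finite conjunctions.

By Lemma \ref{equations}, each curve $\gamma$ has local equations of degree at most $C_1D$. The cross product of their gradients is a vector field of degree at most $D'=dC_1D$. It induces a nonzero $K_\nu$-derivation $\xi_\gamma$ of $K_\nu(\gamma)$. Let $q_\gamma$ be the list of coefficients of its first $j$ components. Introduce variables $q=(q_{i\alpha})$, and define a derivation of $\LL[q]$ by
\[ \Xi=\sum_{i\le j}b_i\partial_i,\qquad b_i=\sum_{|\alpha|\le D'}q_{i\alpha}x^\alpha,\qquad \partial_iq=0. \]
For $f\in\LL[q]$, let $f|_\gamma$ be obtained by restricting the coefficients to $\gamma$ and substituting $q_\gamma$ for $q$. For typical $\gamma$ this is defined, and the chain rule gives $(\Xi f)|_\gamma=\xi_\gamma(f|_\gamma)$. Hence
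\[ I=\{f\in\LL[q]: f|_\gamma=0\text{ for typical }\gamma\} \]
is a radical $\Xi$-stable ideal, possibly the unit ideal. It has two further properties.
\begin{itemize}
\item[(i)] For each $k$, all minors of size $Dk+2$ of the matrix with rows $\Xi^mv_k$, $m\ge0$, lie in $I$.
\item[(ii)] If $\phi\in\LL$ and $\Xi\phi\in I$, then $\phi\in\KK$.
\end{itemize}
Property (i) holds because $h_\gamma(k)\le Dk+1$, and $K_\nu$-linear relations among the coordinates of $v_k|_\gamma$ survive differentiation.

For (ii), we have $\xi_\gamma(\phi|_\gamma)=0$ for typical $\gamma$. So $\phi|_\gamma$ either lies in $K_\nu$, or is a nonconstant $p_\nu$-th power. In the second case its degree as a map to the projective line is at least $p_\nu>\nu\delta_\nu$, whereas B\'ezout's theorem bounds this degree by $O(\delta_\nu)$. Thus $\phi$ is constant on typical curves. Multiply the numerator and denominator of a representative $\phi_\nu$ by the corresponding $G_\nu$. Since $W_\nu$ is a counterexample for $M=\nu$, the function $\phi_\nu$ must be constant on $W_\nu$ for almost all $\nu$. This proves (ii).

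Define
\[ \mathcal N=\Big\{\omega\in\LL^j:\sum_i\omega_ib_i\in I\Big\},\qquad \cD=\Big\{\sum_ic_i\partial_i: c\in\LL^j,\ c\cdot\omega=0\text{ for all }\omega\in\mathcal N\Big\}. \]
If $\phi\in\LL$ is killed by $\cD$, then $(\partial_i\phi)_i\in\mathcal N$, so $\phi\in\KK$ by (ii).

\emph{Step 3: producing short derivations.} Consider extensions $\Omega$ of $\LL$, with commuting extensions of the $\partial_i$, that are algebraic over the field generated by $\LL$ and their constants. Choose one in which the span of the short derivations has the largest dimension. We claim that this span contains $\cD$.

Otherwise some $\omega\in\Omega^j$ annihilates all short derivations but not $\cD$. Then $\omega\notin\Omega\mathcal N$. By extension of scalars, $\Omega\mathcal N$ is the kernel of the map $\Omega^j\to\Omega[q]/I\Omega[q]$ given by the $b_i$. So $\beta=\sum_i\omega_ib_i\notin I\Omega[q]$. The ideal $I\Omega[q]$ is $\Xi$-stable, and it is radical because the characteristic is zero. Choose a minimal prime $\fp$ over it with $\beta\notin\fp$. There is an $a\notin\fp$ with $a\fp\subset I\Omega[q]$. Differentiating $af$ for $f\in\fp$ shows that $\fp$ is $\Xi$-stable.

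Thus $\Xi$ acts on the fraction field $\Omega'$ of $\Omega[q]/\fp$. Choose a transcendence basis of $\Omega'/\Omega$ among the $q_{i\alpha}$, and extend the $\partial_i$ to $\Omega'$ by making this basis constant. The extensions commute. The derivations $\Xi$ and $\sum_ib_i\partial_i$ agree on $\Omega$ and on the basis, so they agree on $\Omega'$. This derivation is short by (i), and $\omega$ does not annihilate it. The short derivations of $\Omega$ remain short in $\Omega'$. This contradicts the choice of $\Omega$ and proves the claim.

\emph{Step 4: bounding the degree.} Use the notation of Section \ref{derSec} for $\Omega$. Let $U\subset\LL^N$ be the smallest $\cD$-stable subspace containing $v_k$. Since $\cD\subset\fg$, we have $\dim U\le H(k)$. Take the basis of $U$ in reduced row echelon form. Applying an element of $\cD$ to a basis vector gives a vector of $U$ whose pivot coordinates vanish, so the result is zero. By Step 2, the basis has entries in $\KK$. Therefore every coordinate of $v_k$ is a $\KK$-combination of its pivot coordinates. For each $k$, this gives
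\begin{equation}\label{hilb}
h_{W_\nu}(k)\le H(k)\quad\text{for almost all }\nu.
\end{equation}

Compare \eqref{hilb} and Proposition \ref{growth}(a) with \eqref{lower}, for a large fixed $k$. Taking $E=1$ shows that $e=j$. Taking $E=(jD)^j+1$ shows that $\deg W_\nu\le(jD)^j$ for almost all $\nu$. By Lemma \ref{equations} and minimality, $\delta_\nu$ is then bounded, so $\LL=\KK(x_1,\dots,x_d)$. On $W_\nu$, each $x_l$ satisfies a nontrivial equation of bounded total degree over $K_\nu[x_1,\dots,x_j]$. Hence $\LL$ is algebraic over $\KK(x_1,\dots,x_j)$, and Proposition \ref{growth}(b) applies.

Let $\ell$ be a large prime, $k=\lfloor(\ell-1)/D\rfloor$, and $E=j!D^j+1$. Since $E\le\deg W_\nu$, we obtain
\[ E\binom{k-E+1+j}{j}\le H(k)\le\ell^j. \]
Dividing by $\ell^j$ and letting $\ell\to\infty$ gives $E\le j!D^j$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{structure}}\label{proofSec}
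Two observations will be used repeatedly. First, refining each class of a $T$-splitting by a $T'$-splitting gives a $(T+T')$-splitting. Second, separating the curves in $Z(f)$ from the others is a $D\deg f$-splitting, in which only the latter curves need marks. This way of dividing a family is taken from Walsh \cite{W}.

\subsection{Returning to bounded degree}
Call $\cL$ \emph{$(j,T)$-confined} if there are a variety $Z$ of complexity at most $T$ and a polynomial $P$ of degree at most $T$ such that $\dim(Z\setminus Z(P))\le j$, every curve of $\cL$ lies in $Z$, and none lies in $Z(P)$. This property passes to subsets of $\cL$.

\begin{prop}\label{split}
There is a constant $0<c\le1$, depending on $d$ and $D$, with the following property. If $1\le T\le cp$, then every finite $(j,T)$-confined set of curves has an $O(T)$-splitting in which each class lies in an irreducible variety of some dimension $i\le j$ and degree at most $i!D^i$.
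\end{prop}
\begin{proof}
We induct on $j\le d$, letting the constants depend on $j$. If $j=0$, the set is empty. Let $\cL$ be nonempty and $(j,T)$-confined. Apply Proposition \ref{chart} to the union of its curves, with $M$ from Proposition \ref{pencil}. We obtain $\delta=O(T)$, $W$, $g$ and $Q$. Put $i=\dim W$. By (b), some curve of $\cL$ is not contained in $Z(Q)$. By (a), all such curves lie in $W$, so $1\le i\le j$.

If $\deg W\le i!D^i$, put $G=1$. Otherwise take $F,G$ from Proposition \ref{pencil}, which applies if $c$ is small. Let $\cL'$ be the set of curves of $\cL$ not contained in $Z(QG)$. It is nonempty by Proposition \ref{chart}(b). On each $\gamma\in\cL'$, mark the $O(T)$ points of $\gamma\cap Z(QG)$. This separates $\cL'$ from $\cL\setminus\cL'$.

In the first case, make $\cL'$ a class. In the second, divide $\cL'$ into sets $\cL'_\lambda$ according to the value $\lambda$ of $F/G$ on each curve. Curves with different values meet only in $Z(G)$, at points already marked. The pair $Z(g,F-\lambda G)$, $Q$ shows that $\cL'_\lambda$ is $(j-1,M\delta)$-confined, because
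\[ Z(g,F-\lambda G)\setminus Z(Q)\subset W\cap Z(F-\lambda G)\subsetneq W. \]
If $c$ is small, the induction hypothesis splits each $\cL'_\lambda$ with $O(T)$ further marks per curve.

The set $\cL\setminus\cL'$ is still $(j,T)$-confined, and its curves carry no marks. Repeat the procedure on it until no curves remain. Each curve is marked in only one round, so the result is an $O(T)$-splitting.
\end{proof}

\subsection{Induction on the dimension}
\begin{proof}[Proof of Theorem \ref{structure}]
Put $T=cA$, and let $T_0$ be as in Lemma \ref{ruled}. Suppose first that $T<T_0$. If $|\cL|>A^{d-1}$, use one class with the variety $K^d$. If not, then $|\cL|=O(1)$, and we mark all intersection points and use single curves as classes.

Now let $T\ge T_0$. We prove the theorem for sets $\cL$ lying in an irreducible variety $W$ of dimension $j$ and degree at most $j!D^j$, by induction on $j$. The case $j=d$ is what we want. For $j=1$ there is at most one curve. For $j\ge2$ there are three cases.

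\emph{Case 1: some $f\notin I(W)$ of degree at most $T_0$ vanishes on $\cP_2(\cL)$.} On each curve $\gamma\not\subset Z(f)$, mark $\gamma\cap Z(f)$, and make $\gamma$ a class by itself. The other curves lie in $W\cap Z(f)$, which has complexity at most $T$ and dimension at most $j-1$. Apply Proposition \ref{split} to them, and then the induction hypothesis to each resulting class.

\emph{Case 2: $|\cL|\le A^{j-1}$.} We have $h_W(T)\ge T^j/j!$, while $h_\gamma(T)\le2DT$ for each curve. So any set of fewer than $T^{j-1}/(2Dj!)$ curves in $W$ lies in $Z(f)$ for some $f\notin I(W)$ of degree at most $T$. This threshold is at least $2$, and it is a constant multiple of $A^{j-1}$. Hence $O(1)$ such zero sets cover $\cL$. Dividing by them in turn gives an $O(A)$-splitting into $(j-1,T)$-confined sets. Again apply Proposition \ref{split} and the induction hypothesis.

\emph{Case 3: neither of the above holds.} Then $|\cL|>A^{j-1}$, and $W$ is doubly ruled by Lemma \ref{ruled}. We take $\cL$ as a single class.
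\end{proof}

In Case 3, $W$ is the common zero set of the polynomials of degree at most $T_0$ that vanish on the curves of the class. It is therefore defined over any subfield over which the curves are defined, as claimed in the introduction.

\section{Sharpness and richer points}
\subsection{Examples}
We work in characteristic zero. The $dN^{d-1}$ axis-parallel lines of an $N\times\dots\times N$ grid in $K^d$ have $N^d$ two-rich points. A $j$-dimensional variety of bounded degree contains $O(N^j)$ grid points, and so $O(N^{j-1})$ of the lines. After we add a sufficiently large constant times $N^{d-1}$ generic lines, the hypothesis of Theorem \ref{main} holds. Thus its bound is sharp.

The degree $j!D^j$ in Theorem \ref{structure} cannot be lowered for any $2\le j<d$. Embed $(\mathbb P^1)^j$ by the forms of multidegree $(D,\dots,D)$, and project generically to $\mathbb P^d$. The map is birational onto a variety of degree $j!D^j$; let $W$ be its affine part. Let $\cL$ consist of the images of the $jN^{j-1}$ axis-parallel lines of a generic grid of side $N$. Take $A=\epsilon N$, with $\epsilon$ a small constant and $N$ large.

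In the splitting from Theorem \ref{structure}, at most $jC\epsilon N^j$ grid points are marked. All curves through an unmarked point belong to one class. Join two random grid points by changing one coordinate at a time. The $j+1$ points on this path are each uniformly distributed, so with probability at least $1/2$ none is marked. Hence some class passes through at least half of the grid. Its variety has bounded degree, so it contains $W$ by the Schwartz--Zippel lemma. It has dimension at most $j$ because $|\cL|<A^j$. So it equals $W$.

Some restriction on the characteristic is needed already for lines in three dimensions; see \cite{K,G2}.

\subsection{Points on $r$ curves}\label{rSec}
For $2\le j\le d$, let $q_j$ be the largest number of curves of $\cL$ in a doubly ruled variety of dimension $j$ and degree at most $j!D^j$. In particular $q_d=|\cL|$. For real curves, degrees and the numbers $q_j$ refer to the complexifications in $\CC^d$.

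\begin{thm}\label{rrich}
Let $\cL$ be a set of $n$ curves, let $r\ge2$, and let $A\ge1$. Then $|\cP_r(\cL)|=O(An/r)$ in each of the following situations.
\begin{itemize}
\item[(a)] The curves lie in $K^d$, we have $q_j\le rA^{j-1}$ for all $j$, and $A\le c'p$ for a suitable $c'=c'(d,D)>0$.
\item[(b)] The curves and points lie in $\RR^d$, any $s\ge2$ distinct points lie on at most $\mu$ common curves, and $q_j\le r^{s/(s-1)}A^{j-1}$ for all $j$. Here the constant also depends on $s$ and $\mu$.
\end{itemize}
\end{thm}

The exponents are those of Walsh \cite{W}, but only varieties of bounded degree appear. For lines in $\RR^d$, part (b) gives
\[ |\cP_r(\cL)|=O\Big(\frac nr+\sum_{j=2}^d n\,q_j^{\frac1{j-1}}\,r^{-\frac{j+1}{j-1}}\Big), \]
which for $d=3$ is the bound of Guth and Katz \cite{GK}.

\begin{proof}
Write $\mathcal I$ for the number of incidences. Let $\cP'\subset\cP_r(\cL)$, and let $\cL'\subset\cL$ lie in an irreducible variety $W$ of dimension $j$ and degree at most $j!D^j$. We show by induction on $j$ that
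\begin{equation}\label{inc}
\mathcal I(\cP',\cL')\le\tfrac r2|\cP'|+O(A|\cL'|).
\end{equation}
The case $j=1$ is clear, and the case $j=d$ implies the theorem.

It suffices to find $f\notin I(W)$ of degree $O(A)$ such that \eqref{inc} holds with $\cP'\setminus Z(f)$ in place of $\cP'$. Indeed, the points in $Z(f)$ have $O(A|\cL'|)$ incidences with curves not in $Z(f)$. Split the curves in $W\cap Z(f)$ by Proposition \ref{split}. Apart from $O(A|\cL'|)$ marked incidences, each point in $Z(f)$ is incident to only one class. We can then sum the induction hypothesis over the classes.

If $W$ is not doubly ruled, Lemma \ref{ruled} provides $f$. So assume that $|\cL'|\le q_j$, and let $T$ be a large constant multiple of $A$.

In case (a) we interpolate with an auxiliary variable, as Lewko \cite{L} does in the plane. Choose distinct labels $z_\gamma\in K$. Since $\frac r2h_W(T)>(DT+1)|\cL'|$, there are polynomials $f_0,\dots,f_{\lfloor r/2\rfloor}$ of degree at most $T$, not all in $I(W)$, such that $\sum_if_iz_\gamma^i$ vanishes on $\gamma$ for every $\gamma\in\cL'$. If a point $x$ lies on more than $r/2$ of these curves, then $\sum_if_i(x)z^i$ has more roots than its degree allows, so all $f_i(x)=0$. Take $f$ to be any $f_i\notin I(W)$.

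In case (b), take a generic real linear map $\psi\colon\CC^d\to\CC^j$. It is dominant on $W$, and the curves have distinct images. Guth's partitioning theorem \cite[Theorem 0.3]{G1} gives a nonzero real polynomial $P$ of degree at most $T$ such that each component of $\RR^j\setminus Z(P)$ meets $O(T^{1-j}|\cL'|)$ of the projected curves. Each projected curve meets $O(T)$ components \cite{BB}. Put $f=P\circ\psi$. Suppose that the preimage in $\RR^d$ of a component contains $m_0$ points of $\cP'$ and meets $n_0$ curves of $\cL'$. By the K\H{o}v\'ari--S\'os--Tur\'an theorem, it contains $O(m_0n_0^{1-1/s}+n_0)$ incidences. Since $n_0=O((A/T)\,r^{s/(s-1)})$, this is at most $\frac r2m_0+O(n_0)$ when $T/A$ is large enough. Summing over the components finishes the proof.
\end{proof}

\end{document}
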